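\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\PG}{\mathbb{P}^{\mathrm{G}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\large\bf Universality of the critical window and of small deviations\\ for the phase transition in convex signal recovery}
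\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{center}
\begin{minipage}{0.83\textwidth}\footnotesize
{\bf Abstract.} We study the number of random linear constraints needed to reduce a convex cone to the origin, when the coefficients are independent and standardized and have bounded moments. For every cone, this number equals the statistical dimension up to an error of essentially optimal size. If no single coordinate dominates the cone, then under a mild further condition its distribution agrees with the Gaussian one, both inside the critical window and in the polynomially small tails. In particular, the Donoho--Tanner transition for $\ell^1$ minimization has a universal profile. The proof is a row by row comparison in which every error term carries the probability of the event being compared.
\end{minipage}
\end{center}

\vspace{4mm}

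\section{Introduction and main result}

A sparse vector in $\R^n$ can be reconstructed from $m<n$ random linear measurements by minimizing the $\ell^1$ norm. For Gaussian measurements, the probability of success jumps from zero to one as $m$ crosses an explicit threshold \cite{D06}, and the same happens for other convex regularizers \cite{ALMT14}. When the sparsity is proportional to $n$, the jump takes place in a window of width $\sqrt n$, inside which the success probability has a Gaussian profile \cite{GNP17}. Donoho and Tanner \cite{DT09} compared Gaussian and non-Gaussian ensembles in a large experiment, and found that the discrepancies between the success frequencies fade as the dimension grows. The \emph{location} of the jump has since been proved to be universal up to an error $o(n)$ \cite{ASH19,BLM15,OT18}. Is the transition itself, with its width, its profile and its tails, universal as well?

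The known proofs do not resolve the scale $\sqrt n$. They regularize the optimization problem or approximate it by an algorithm, and the resulting error is larger than the window. Moreover, their error bounds for probabilities are additive, which is of little use when the probability of failure is itself small. Here we answer the question affirmatively by adapting an idea of Erd\H{o}s and Xu \cite{EX23} from the study of the largest eigenvalue of Wigner matrices. They arrange a comparison with the Gaussian model so that each error term contains the probability of a slightly larger rare event, and then they iterate. In our setting this has two benefits: (i) no density or Gaussian component is required, so random signs are included, and (ii) failure probabilities of any polynomial order are transferred from the Gaussian model with a multiplicative error.

\bigskip

We first formulate the problem and recall the Gaussian theory. Let $a_1,a_2,\ldots$ be random vectors in $\R^n$ and let $A_m$ be the matrix with rows $a_1,\ldots,a_m$. For a closed convex cone $\cK\subset\R^n$ define the \emph{threshold}
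\begin{equation}\label{M}
M:=\min\big\{m\ge0:\ \cK\cap\ker A_m=\{0\}\big\}.
\end{equation}
The main example comes from a vector $x^0\in\R^n$ with support $S$ and signs $s_j=\sgn x^0_j$. This vector is the unique solution of
\begin{equation}\label{BP}
\text{minimize }\ \|x\|_1\quad\text{subject to}\quad A_mx=A_mx^0
\end{equation}
if and only if $m\ge M$, where $M$ is the threshold of the descent cone
\begin{equation}\label{descent}
\cD:=\Big\{z\in\R^n:\ \sum_{j\in S}s_jz_j+\sum_{j\notin S}|z_j|\le0\Big\}.
\end{equation}

Let $\Pi_{\cK}$ be the metric projection onto $\cK$ and let $g$ be a standard Gaussian vector in $\R^n$. The \emph{statistical dimension} of $\cK$ is
\[
\delta(\cK):=\E|\Pi_{\cK}g|^2 .
\]
It is the mean of an integer valued random variable $V$, whose law is given by the conic intrinsic volumes of $\cK$. For a polyhedral cone, $V$ is the dimension of the face that contains $\Pi_{\cK}g$ in its relative interior. We write $\sigma^2:=\Var V$, and we use $\PG$ for probabilities when the rows are standard Gaussian. The Crofton formula and the interlacing of intrinsic volumes \cite[Section 5]{ALMT14} give
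\begin{equation}\label{crofton}
\P(V>m)\le\PG(M>m)\le\P(V\ge m).
\end{equation}
One always has $\sigma^2\le2\delta(\cK)$ \cite{MT14}. Goldstein, Nourdin and Peccati \cite{GNP17} proved that along any sequence of cones
\begin{equation}\label{GNP}
\frac{V-\delta(\cK)}{\sigma}\ \Longrightarrow\ \mathcal N(0,1),\qquad\text{provided that }\sigma\to\infty\text{ and }\sigma^2\ge c\,\delta(\cK).
\end{equation}

Much less is known for other distributions. The small ball method gives $M\le C\delta(\cK)$ for subgaussian rows \cite{M15,T15}. Bayati, Lelarge and Montanari \cite{BLM15} identified the limit of $M/n$ for \eqref{BP} under a regularity assumption on the entries. The closest result to ours is due to Oymak and Tropp \cite{OT18}, who proved that $M=\delta(\cK)+o(n)$ for general cones and symmetric entries, under weaker moment assumptions than those below. Dependent entries and related regression problems are treated in \cite{ASH19,DSL24,HS23}. For orthants and hypercubes, exact formulas follow from sign symmetry \cite{DT10,W62}, but this argument does not apply to \eqref{descent}. We know of no earlier result that determines the probability of success of \eqref{BP} inside the window for non-Gaussian independent entries.

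\subsection{Main result}
We assume that the entries $a_{ij}$ are independent real random variables, whose laws may depend on $i$, $j$ and $n$, and that
\begin{equation}\label{moments}
\E a_{ij}=0,\qquad \E a_{ij}^2=1,\qquad \E|a_{ij}|^p\le\mu_p\quad(p\ge3),
\end{equation}
with constants $\mu_p$ independent of $n$. All estimates are uniform in the cone and in the laws of the entries, subject to \eqref{moments}. Our first theorem locates the transition for an arbitrary cone.

\begin{theorem}\label{thm:location}
Assume \eqref{moments} and fix $\epsilon,D>0$. Let $\cK\subset\R^n$ be a closed convex cone and set $\delta=\delta(\cK)$. For $n\ge n_0(\epsilon,D)$, with probability at least $1-n^{-D}$,
\begin{equation}\label{location}
|M-\delta|+\sup_{m\ge0}\big|\delta(\cK\cap\ker A_m)-(\delta-m)_+\big|\le n^\epsilon\big(1+\sqrt\delta\big).
\end{equation}
\end{theorem}

In view of \eqref{crofton} and \eqref{GNP}, the bound is optimal up to the factor $n^\epsilon$. The next theorem describes $M$ on a scale below $\sqrt\delta$. We denote the coordinate vectors by $e_1,\ldots,e_n$.

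\begin{theorem}\label{thm:main}
Assume \eqref{moments} and fix $\alpha,D>0$ and $0<\gamma\le1/2$. Let $\cK\subset\R^n$ be a closed convex cone with $\delta=\delta(\cK)\ge n^\alpha$ and
\begin{equation}\label{influence}
\max_{j}\big[\delta(\cK)-\delta(\cK\cap e_j^\perp)\big]\le\delta^{1-\gamma}.
\end{equation}
Suppose that either $\delta\ge n^{9/20}$, or $\E a_{ij}^3=0$ for all $i,j$. Set $\zeta=\delta^{-\gamma/50}$ and $W=\zeta\sqrt\delta$. Then for $n\ge n_0(\alpha,\gamma,D)$ and all $m$,
\begin{align}
(1-\zeta)\,\PG(M>m+W)-n^{-D}&\le\P(M>m)\le(1+\zeta)\,\PG(M>m-W)+n^{-D},\label{right}\\
(1-\zeta)\,\PG(M\le m-W)-n^{-D}&\le\P(M\le m)\le(1+\zeta)\,\PG(M\le m+W)+n^{-D}.\label{left}
\end{align}
\end{theorem}

When $\sigma$ is of order $\sqrt\delta$, the shift $W$ is polynomially smaller than the window. The theorem then identifies the profile of the transition. It also identifies, to the same accuracy $W$, the number of rows that brings the probability of failure down to any given inverse power of $n$. For $\ell^1$ minimization we obtain the following statement, which is proved in the Appendix.

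\begin{corollary}\label{cor:l1}
Assume \eqref{moments} and fix $\alpha>0$. Let $x^0$ have $k$ nonzero entries, where $n^\alpha\le k\le(1-\alpha)n$. Suppose that either $k\ge\sqrt n$, or $\E a_{ij}^3=0$ for all $i,j$. Then \eqref{right} and \eqref{left} hold for $\cK=\cD$ with $\gamma=1/2$. Moreover, with $\Phi$ the standard normal distribution function,
\[
\lim_{n\to\infty}\ \sup_m\ \Big|\P\big(x^0\text{ is the unique solution of \eqref{BP}}\big)-\Phi\Big(\frac{m-\delta(\cD)}{\sigma}\Big)\Big|=0 .
\]
\end{corollary}

The proof follows the statistical dimension of $\cK\cap\ker A_m$ as rows are added. Proposition \ref{prop:row} shows that a new row lowers it by one on average, with an error that is a negative power of the current dimension. This makes the statistical dimension an approximate martingale, which gives Theorem \ref{thm:location} and links $M$ to a smooth observable. In Theorem \ref{thm:comparison} we compare this observable with its Gaussian counterpart. The exchange of rows is Lindeberg's method, as used in \cite{KM11,OT18}, and the analysis of one added row is in the spirit of leave-one-out arguments \cite{EK18}. The treatment of rare events is taken from \cite{EX23}, see Remark \ref{rem:EX}.

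Some condition like \eqref{influence} should be expected. By \eqref{row1}, the effect of a row is a quadratic form in its entries, and the variance of this form depends on the fourth moment if one coordinate dominates. We have not optimized the exponents in Theorem \ref{thm:main}. We also note that our results concern a fixed vector $x^0$, and not the simultaneous recovery of all sparse vectors.

\medskip
{\it Notation:} Positive constants $c,C$ are independent of $n$ and may differ between occurrences. We write $|\cdot|$ for the Euclidean norm. The Gaussian vector $g$ is independent of the rows.

\begin{definition}
For $n$-dependent random variables $X$ and $Y\ge0$ we write $X\prec Y$, or $X=O_\prec(Y)$, if $\P(|X|>n^\epsilon Y)\le n^{-D}$ for all $\epsilon,D>0$ and $n\ge n_0(\epsilon,D)$. An event has \emph{very high probability} if its complement has probability at most $n^{-D}$ for every $D$ and all large $n$.
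\end{definition}

All variables below have polynomially bounded moments, so these bounds are preserved under expectations and under integration over a parameter. If $b$ has independent centered coordinates with uniformly bounded moments, then for a deterministic vector $z$ and matrix $P$ (see e.g.\ \cite[Chapter 7]{EY17})
\begin{equation}\label{LDE}
\ip bz\prec|z|,\qquad \ip b{Pb}-\E\ip b{Pb}\prec\|P\|_{\mathrm{HS}}.
\end{equation}

\section{Proof of Theorems \ref{thm:location} and \ref{thm:main}}

\subsection{Projections onto a cone}
Let $K$ be a closed convex cone with polar cone $K^\circ$. We recall that
\begin{equation}\label{proj}
|\Pi_Kv|=\operatorname{dist}(v,K^\circ)=\sup_{z\in K,\,|z|\le1}\ip vz,\qquad \ip v{\Pi_Kv}=|\Pi_Kv|^2 .
\end{equation}
The map $\Pi_K$ is $1$-Lipschitz and positively homogeneous, and it is the gradient of the convex function $\frac12|\Pi_Kv|^2$. Hence its Jacobian $P(v)$ exists almost everywhere, is symmetric, and satisfies
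\begin{equation}\label{jac}
0\le P(v)\le I,\qquad P(v)v=\Pi_Kv .
\end{equation}
For a closed convex cone $K'\subset K$, the inequality $|v-z|^2\ge|v-\Pi_Kv|^2+|\Pi_Kv-z|^2$ with $z=\Pi_{K'}v\in K$ gives
\begin{equation}\label{pyth}
|\Pi_Kv-\Pi_{K'}v|^2\le|\Pi_Kv|^2-|\Pi_{K'}v|^2 .
\end{equation}

\begin{lemma}\label{lem:width}
If $b$ has independent centered coordinates with uniformly bounded moments, then $|\Pi_Kb|\prec1+\sqrt{\delta(K)}$.
\end{lemma}

\begin{proof}
The function $N(v)=|\Pi_Kv|$ is convex. Let $b'$ be an independent copy of $b$, let $\varepsilon$ be a vector of independent signs, and let $\circ$ denote the entrywise product. By Jensen's inequality, $\E N(b)^p\le\E N(\varepsilon\circ(b-b'))^p$ for $p\ge1$. The function $v\mapsto\E N(\varepsilon\circ v)^p$ is convex and even in each coordinate, so it is at most $\|v\|_\infty^p\,\E N(\varepsilon)^p$. Jensen's inequality and Gaussian concentration give $\E N(\varepsilon)^p\le C_p\E N(g)^p\le C_p(1+\sqrt{\delta(K)})^p$. Since $\|b-b'\|_\infty\prec1$, the claim follows from Markov's inequality.
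\end{proof}

The following proposition, proved in Section \ref{sec:row}, is the main technical input.

\begin{proposition}\label{prop:row}
Fix $\alpha>0$. Let $K$ be a closed convex cone with $u:=\delta(K)\ge n^\alpha$ and let $a$ be a row satisfying \eqref{moments}. Define
\[
L:=\delta(K)-\delta(K\cap a^\perp)\ge0,\qquad \Sigma:=\E\big[(\Pi_Kg)(\Pi_Kg)^{\mathsf T}\big],\qquad \theta:=u^{-1/2}\big(1+\max_j\Sigma_{jj}^{1/2}\big).
\]
Set $\omega:=0$ if all coordinates of $a$ have vanishing third moment, and $\omega:=nu^{-5/2}$ otherwise. Then
\begin{align}
L&=u^{-1}\ip a{\Sigma a}+O_\prec(u^{-1/2}),\label{row1}\\
\E L&=1+O_\prec\big(u^{-1/2}(\theta^{1/4}+\omega)\big).\label{row2}
\end{align}
\end{proposition}

Since $\Tr\Sigma=u$ and $\sum_j\Sigma_{jj}^2\le u^2\theta^2$, the estimate \eqref{row1} implies
\begin{equation}\label{row3}
L\prec1,\qquad \E L=1+O_\prec(u^{-1/2}),\qquad \E L^2=1+2u^{-2}\Tr\Sigma^2+O_\prec(\theta^2+u^{-1/2}).
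\end{equation}

\subsection{Link of the threshold to the statistical dimension}

\begin{proof}[Proof of Theorem \ref{thm:location}]
Fix a small $\alpha>0$. Let $\mathcal F_i$ be generated by the first $i$ rows, and put
\[
\delta_i:=\delta(\cK\cap\ker A_i),\qquad L_{i+1}:=\delta_i-\delta_{i+1},\qquad \tau:=\min\{i:\delta_i<n^\alpha\}.
\]
On $\{i<\tau\}$ we apply \eqref{row3} conditionally on $\mathcal F_i$. For fixed $p$, small $\epsilon>0$ and large $n$ it gives
\begin{equation}\label{drift}
\E[L_{i+1}^p|\mathcal F_i]\le n^\epsilon,\qquad \big|\E[L_{i+1}|\mathcal F_i]-1\big|\le n^\epsilon\delta_i^{-1/2}\le\tfrac12 .
\end{equation}
Using $\sqrt{\delta_i}-\sqrt{\delta_{i+1}}\ge L_{i+1}/(2\sqrt{\delta_i})$ and telescoping, we find for every $i$ that
\[
\E\big[(\tau-i)_+\big|\mathcal F_i\big]\le2\delta,\qquad \E\Big[\sum_{i\le j<\tau}\delta_j^{-1/2}\Big|\mathcal F_i\Big]\le4\sqrt\delta .
\]
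If $Z_j\ge0$ is adapted and $\E[\sum_{j\ge i}Z_j|\mathcal F_i]\le B$ for all $i$, then $\E(\sum_jZ_j)^p\le p!B^p$, as one sees by expanding the power and conditioning successively. Therefore $\tau\prec\delta$ and $\sum_{j<\tau}\delta_j^{-1/2}\prec\sqrt\delta$. The second bound controls the accumulated error in the conditional means in \eqref{drift}. The martingale with increments $\mathbf 1(i<\tau)(L_{i+1}-\E[L_{i+1}|\mathcal F_i])$ is controlled up to time $n^\epsilon\delta$ by Burkholder's inequality. Together these give
\begin{equation}\label{uptotau}
\max_{i\le\tau}|\delta_i+i-\delta|\prec\sqrt\delta,\qquad\text{and hence}\qquad \tau=\delta+O_\prec(\sqrt\delta+n^\alpha).
\end{equation}

Clearly $M\ge\tau$. To bound $M-\tau$ we use the small ball method \cite{M15,T15}. Condition on $\mathcal F_\tau$, set $K=\cK\cap\ker A_\tau$, and suppose that $K\ne\{0\}$. Denote the next $\ell=\lceil n^{2\alpha}\rceil$ rows by $a_1',\ldots,a_\ell'$. For $\psi(s)=\min(|s|,1)$ and any unit vector $z$, the Paley--Zygmund inequality gives $\E\psi(\ip{a_i'}z)\ge c$. Let
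\[
Z:=\sup_{z\in K,\,|z|=1}\ \sum_{i=1}^\ell\big[\E\psi(\ip{a_i'}z)-\psi(\ip{a_i'}z)\big].
\]
Symmetrization and the contraction principle \cite[Theorem 4.12]{LT91} bound $\E Z$ by $2\E|\Pi_K\sum_i\varepsilon_ia_i'|$, with independent signs $\varepsilon_i$. By Lemma \ref{lem:width}, applied conditionally on the signs, this is $O_\prec(\sqrt\ell\,n^{\alpha/2})$. The bounded differences inequality gives $Z-\E Z\prec\sqrt\ell$. So $Z<c\ell$ with very high probability, and then no unit vector of $K$ is orthogonal to all $\ell$ rows. Thus $M\le\tau+\ell$.

Finally, for $i>\tau$ both $\delta_i$ and $(\delta-i)_+$ are $O_\prec(\sqrt\delta+n^\alpha)$, by monotonicity and \eqref{uptotau}. As $\alpha$ was arbitrary, \eqref{location} follows.
\end{proof}

For the rest of this section we work under the assumptions of Theorem \ref{thm:main}. We set
\begin{equation}\label{param}
w:=\delta^{1/2-\gamma/25},\qquad m_0:=\lfloor\delta-w^2\rfloor,\qquad X:=\delta(\cK\cap\ker A_{m_0}).
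\end{equation}
Theorem \ref{thm:location} gives $X=w^2+O_\prec(\sqrt\delta)$, and $\sqrt\delta$ is polynomially smaller than $w^2$. We apply the same theorem again, conditionally on $A_{m_0}$, to the cone $\cK\cap\ker A_{m_0}$ and the remaining rows. The result is
\begin{equation}\label{link}
M=m_0+X+O_\prec(w).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
By \eqref{link}, it is enough to compare the tails of $X$ for two ensembles.

\begin{theorem}\label{thm:comparison}
Let $A$ and $A'$ be two ensembles satisfying the assumptions of Theorem \ref{thm:main}, and let $X$ and $X'$ be given by \eqref{param}. Set $\lambda=\delta^{-\gamma/30}$. For every $D>0$ there is a constant $J=J(\alpha,\gamma,D)$ such that, for large $n$ and all $E\in\R$,
\begin{align}
\P(X\ge E)&\le(1+2\lambda)\,\P(X'\ge E-Jw)+n^{-D},\label{comp1}\\
\P(X\le E)&\le(1+2\lambda)\,\P(X'\le E+Jw)+n^{-D}.\label{comp2}
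\end{align}
\end{theorem}

Theorem \ref{thm:main} follows at once. Take $A'$ Gaussian and use \eqref{link} for both ensembles. Since $W/w=\delta^{\gamma/50}$ is a positive power of $n$ and $2\lambda\le\zeta$, we get the upper bounds in \eqref{right} and \eqref{left}. Exchanging the roles of $A$ and $A'$ gives the lower bounds.

\begin{remark}\label{rem:EX}
A direct summation of the exchange errors would give an additive error $\lambda$, which says nothing about events of probability $n^{-10}$. As in \cite{EX23}, we use the fact that the derivatives of the cutoff function live on a slightly larger rare event. The probability of that event is not known for the interpolating ensembles. It obeys the same inequality, however, so finitely many iterations reduce everything to the reference ensemble. The statistical dimension takes the place of the Green function observable of \cite{EX23}, and Proposition \ref{prop:row} takes the place of the cumulant expansion.
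\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Take $A$ and $A'$ independent. For $0\le i\le m_0$, let $X_i$ be the variable \eqref{param} for the matrix whose first $i$ rows come from $A$ and whose other rows come from $A'$. Thus $X_0=X'$ and $X_{m_0}=X$. Fix a smooth nondecreasing function $F$ with $F=0$ on $(-\infty,0]$ and $F=1$ on $[1,\infty)$, and define
\[
p_i(E):=\E F\Big(\frac{X_i-E}{w}\Big).
\]

Fix $i\ge1$, and let $K$ be the intersection of $\cK$ with the kernels of the $m_0-1$ rows that $X_i$ and $X_{i-1}$ have in common. With $u=\delta(K)$ we have $X_i=u-L$ and $X_{i-1}=u-L'$, where $L$ and $L'$ are the losses caused by the $i$-th rows of $A$ and $A'$.

We first check the parameters in Proposition \ref{prop:row}. Theorem \ref{thm:location} applies to the common rows, both for $\cK$ and for each $\cK\cap e_j^\perp$. It gives $u=w^2+O_\prec(\sqrt\delta)$ and, together with \eqref{pyth} and \eqref{influence},
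\[
\Sigma_{jj}\le\delta(K)-\delta(K\cap e_j^\perp)\le\delta^{1-\gamma}+O_\prec(\sqrt\delta).
\]
Consequently $\theta^{1/4}\prec\delta^{-23\gamma/200}$. Either $\omega=0$, or $n\le\delta^{20/9}$ and then $\omega\prec\delta^{20/9-12/5}\le\delta^{-1/6}$. By \eqref{row2} and \eqref{row3}, with very high probability in $K$,
\begin{equation}\label{match}
\frac{|\E[L-L'|K]|}{w}+\frac{|\E[L^2-L'^2|K]|}{w^2}+\frac{\E[L^3+L'^3|K]}{w^3}\prec\frac{\delta^{-23\gamma/200}}{w^2}=\delta^{-1-7\gamma/200}.
\end{equation}

Now expand $F((u-E-L)/w)$ and $F((u-E-L')/w)$ to second order around $(u-E)/w$, with third order remainders. Both functions vanish if $u\le E$, because $L,L'\ge0$. Since $7/200>1/30$ and $m_0\le\delta$, we obtain from \eqref{match} that, for any $D'>0$,
\[
|p_i(E)-p_{i-1}(E)|\le\frac{\lambda}{m_0}\,\P(u>E)+n^{-D'} .
\]
With very high probability $L\le w$. In that case $u>E$ implies $X_i\ge E-w$, and hence $F((X_i-E+2w)/w)=1$. So $\P(u>E)\le p_i(E-2w)+n^{-D'}$. Summing over $i$, we see that $p^*:=\max_ip_i$ satisfies
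\begin{equation}\label{recursion}
p^*(E)\le p_0(E)+\lambda\,p^*(E-2w)+2n^{1-D'}\qquad\text{for all }E\in\R .
\end{equation}
We iterate \eqref{recursion} $J_0$ times. Using that $p_0$ is nonincreasing and $p^*\le1$, we get
\[
p^*(E)\le(1+2\lambda)\,p_0(E-2J_0w)+\lambda^{J_0}+4n^{1-D'} .
\]
As $\lambda\le n^{-\alpha\gamma/30}$, the last two terms add up to at most $n^{-D}$ for suitable constants $J_0$ and $D'$. Finally $\P(X\ge E)\le p^*(E-w)$ and $p_0(E)\le\P(X'\ge E)$, which proves \eqref{comp1}.

For \eqref{comp2} we use $q_i:=1-p_i$. If $u\ge E+2w$ and $L,L'\le w$, both values of $F$ are equal to one and the derivatives of $F$ in the expansion vanish. The error terms therefore carry the factor $\P(u<E+2w)$, which is at most $q_i(E+2w)$ because $X_i\le u$. This gives \eqref{recursion} with $q$ in place of $p$ and $E+2w$ in place of $E-2w$, and we iterate as before.
\end{proof}

\section{The effect of one row: proof of Proposition \ref{prop:row}}\label{sec:row}

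In this section $a_j$ denotes the $j$-th coordinate of the row $a$, and $\kappa_j:=\E a_j^3$.

We may assume that $|a_j|\le n^{\alpha/10}$. Indeed, fix a large $D'$. Replace $a_j$ by $a_j\mathbf 1(|a_j|\le n^{\alpha/10})$ with probability $1-n^{-D'}$, and with the remaining probability by a two-point variable chosen to restore the first three moments. By \eqref{moments}, the first three moments required of this variable are $\E a_j^l+o(1)$, $l=1,2,3$, so it exists and is bounded. The row changes with probability $O(n^{1-D'})$. This is harmless, as $0\le L\le n$ and $D'$ is arbitrary.

Fix $\epsilon>0$, small compared with $\alpha$, and let $Y:=n^\epsilon u^{-1/2}$. We write $O_*(Z)$ for $O_\prec(n^{C\epsilon}Z)$ with an absolute constant $C$, uniformly in $|y|\le Y$. Since $\epsilon$ is arbitrary, it suffices to prove \eqref{row1} and \eqref{row2} with $O_*$ in place of $O_\prec$. Define
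\[
g_y:=g-ya,\qquad x_y:=\Pi_Kg_y,\qquad P_y:=P(g_y),\qquad h(y):=|x_y|^2,\qquad Q(y):=\ip a{P_ya}.
\]
The function $h$ is convex and $h'=-2\ip a{x_y}$. Almost surely $\frac{\dd}{\dd y}x_y=-P_ya$ for almost every $y$, so that $h''=2Q$. The polar of $K\cap a^\perp$ is the closure of $K^\circ+\R a$, and hence \eqref{proj} gives
\begin{equation}\label{Delta}
L=\E[\Delta|a],\qquad \Delta:=h(0)-\inf_{y\in\R}h(y).
\end{equation}
We will show that $h$ is close to a parabola with leading coefficient $u$. The difficulty is that $P_y$ depends on $a$ in a discontinuous way. We get around it by conditioning on $g_y$.

\medskip
\noindent{\it Step 1. The trace of $P_y$.}
Lemma \ref{lem:width} gives $|x_y|\prec\sqrt u$. The same lemma and \eqref{proj} show that any vector $b$ as in the lemma satisfies
\begin{equation}\label{widthx}
\ip b{x_y}\prec u,
\end{equation}
even if $b$ depends on $a$ and $g$. In particular $h'\prec u$. Gaussian concentration gives $h(0)=u+O_\prec(\sqrt u)$, so
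\begin{equation}\label{hy}
h(y)=u+O_*(\sqrt u),\qquad \ip g{x_y}=h(y)+y\ip a{x_y}=u+O_*(\sqrt u).
\end{equation}
Meyer's inequality \cite[Section 1.5]{N06} states that for a Lipschitz map $G:\R^n\to\R^n$ and $1<p<\infty$,
\[
\big\|\ip g{G(g)}-\operatorname{div}G(g)\big\|_{L^p}\le C_p\Big(\big\||G(g)|\big\|_{L^p}+\big\|\|\nabla G(g)\|_{\mathrm{HS}}\big\|_{L^p}\Big),
\]
with $C_p$ independent of $n$. (For $p=2$ this device is used in high-dimensional regression in \cite{BZ21}.) We apply it conditionally on $a$ to $G(g)=x_y$. Here $\operatorname{div}G=\Tr P_y$ and $\|\nabla G\|_{\mathrm{HS}}^2\le\Tr P_y$. Together with \eqref{hy}, the inequality first gives $\|\Tr P_y\|_{L^p}=O_*(u)$ for each $p$, and then
\begin{equation}\label{trace}
\Tr P_y=u+O_*(\sqrt u).
\end{equation}

\medskip
\noindent{\it Step 2. The law of $a$ given $g_y$.}
Fix $|y|\le Y$. Given $g_y$, the coordinates of $a$ are independent. If $(g_y)_j=v$, the law of $a_j$ is reweighted by a factor proportional to $\exp(-yva_j-y^2a_j^2/2)$. For $|v|\le n^{\alpha/10}$ the exponent is bounded, so all conditional moments are bounded. Taylor expansion in $y$ shows that the conditional mean is $-yv+\varrho_j(y,v)$, where
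\begin{equation}\label{rho}
\varrho_j(y,v)=\tfrac12\kappa_jy^2(v^2-1)+O\big(|y|^3(1+|v|)^3\big).
\end{equation}
The derivatives of the remainder in $y$ and $v$ are $O(y^2(1+|v|)^3)$ and $O(|y|^3(1+|v|)^3)$, respectively. In the same way, the conditional variance and the conditional third central moment are
\begin{equation}\label{condvar}
s_j=1-\kappa_jyv+O\big(y^2(1+|v|)^2\big)\qquad\text{and}\qquad \kappa_j+O\big(|y|(1+|v|)\big).
\end{equation}
For larger $|v|$, the function $\varrho_j$ and its first derivatives are bounded by a polynomial in $n$ and $|v|$. Such values of $(g_y)_j$ have negligible probability.

We decompose
\[
a=\bar a+b,\qquad \bar a:=\E[a|g_y]=-yg_y+r_y,\qquad (r_y)_j:=\varrho_j\big(y,(g_y)_j\big).
\]
Let $q=3$ if all $\kappa_j$ vanish, and $q=2$ otherwise. The vectors $r_y$ and $\dot r_y:=\frac{\dd}{\dd y}r_y$ have independent coordinates. They are centered, because $\E\bar a=\E g_y=0$ for every $y$. By \eqref{rho}, the coordinates of $Y^{-q}r_y$ and $Y^{1-q}\dot r_y$ have bounded moments. So \eqref{widthx} gives
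\begin{equation}\label{rx}
\ip{r_y}{x_y}\prec Y^qu,\qquad \ip{\dot r_y}{x_y}\prec Y^{q-1}u .
\end{equation}

Set $R(y):=\ip{r_y}{P_yr_y}\ge0$. By \eqref{jac} we have $\ip{\bar a}{P_y\bar a}\le2y^2h(y)+2R(y)$. The conditional version of \eqref{LDE} gives $\ip b{P_y\bar a}\prec\ip{\bar a}{P_y\bar a}^{1/2}$. Inserting the decomposition of $a$ into $Q$ and using \eqref{condvar}, we obtain
\begin{equation}\label{e}
e(y):=Q(y)-u=\Xi+B+O_*\big(1+R(y)\big),
\end{equation}
where
\[
\Xi:=\ip b{P_yb}-\sum_j(P_y)_{jj}s_j,\qquad B:=\Tr P_y-u-y\sum_j\kappa_j(P_y)_{jj}(g_y)_j .
\]
Both $\Xi$ and $B$ are $O_*(\sqrt u)$, by \eqref{LDE} and \eqref{trace}.

\medskip
\noindent{\it Step 3. The remainder $R$.}
From \eqref{rho} we have the simple bound
\begin{equation}\label{Rsimple}
R(y)\le|r_y|^2=O_*(nu^{-2}).
\end{equation}
We also need a bound that does not involve the ambient dimension. Since $r_y=a-b+yg_y$,
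\[
R(y)=\ip{r_y}{P_ya}-\ip{P_yr_y}b+y\ip{r_y}{x_y}.
\]
The second term is $O_\prec(R(y)^{1/2})$ by \eqref{LDE}, and the third is $O_*(1)$ by \eqref{rx}. Hence $R(y)\le2\ip{r_y}{P_ya}+O_*(1)$. Recalling that $P_ya=-\frac{\dd}{\dd y}x_y$, we integrate by parts and use \eqref{rx}:
\[
\int_{-Y}^Y\ip{r_y}{P_ya}\,\dd y=-\Big[\ip{r_y}{x_y}\Big]_{-Y}^Y+\int_{-Y}^Y\ip{\dot r_y}{x_y}\,\dd y\prec Y^qu .
\]
Therefore
\begin{equation}\label{Rint}
\frac1Y\int_{-Y}^YR(y)\,\dd y=O_*\big(u^{(3-q)/2}\big),\qquad\text{and by \eqref{e}}\qquad \int_{-Y}^Y|e(y)|\,\dd y=O_*(1).
\end{equation}

\medskip
\noindent{\it Step 4. Proof of \eqref{row1}.}
Let $T:=u^{-1/2}\ip a{x_0}$ and $y_0:=u^{-1/2}T$. Since $a$ and $x_0$ are independent, $T\prec1$ and $\E T^2=1$. Taylor's formula reads
\[
h(0)-h(y)=T^2-u(y-y_0)^2-\cE(y),\qquad \cE(y):=2\int_0^y(y-y')e(y')\,\dd y' .
\]
By \eqref{Rint}, $\sup_{|y|\le Y}|\cE'(y)|=O_*(1)$. With very high probability $|y_0|\le Y/2$, and then $h'(-Y)<0<h'(Y)$. So the convex function $h$ attains its minimum in $[-Y,Y]$, and
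\begin{equation}\label{Deltaexp}
\Delta=T^2-\cE(y_0)+O_*(u^{-1}),\qquad \cE(y_0)=O_*(u^{-1/2}).
\end{equation}
Taking the expectation over $g$ in \eqref{Deltaexp} and using \eqref{Delta} proves \eqref{row1}.

\medskip
\noindent{\it Step 5. Proof of \eqref{row2}.}
We must improve the bound on $\cE(y_0)$ in expectation. Throughout this step $y=t/\sqrt u$ with $|t|\le n^\epsilon$. With very high probability,
\begin{equation}\label{Ekernel}
\cE(y_0)=\frac2u\int_{-n^\epsilon}^{n^\epsilon}\big(\sgn(t)(T-t)\big)_+\,e(y)\,\dd t .
\end{equation}

We first record some consequences of \eqref{Rint}. We have
\begin{equation}\label{ax}
\ip a{x_0}-\ip a{x_y}=\int_0^yQ(y')\,\dd y'=yu+O_*(1).
\end{equation}
It follows that $\ip a{x_y}=O_*(\sqrt u)$, and hence $h(y)=h(0)+O_*(1)$. Gaussian integration by parts and the identity in \eqref{hy} now give
\begin{equation}\label{meantrace}
\E\Tr P_y=\E\ip g{x_y}=u+O_*(1).
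\end{equation}
Projections onto convex sets satisfy $|x_y-x_0|^2\le\ip{g_y-g}{x_y-x_0}$, and the right side is $O_*(1)$ by \eqref{ax}. Gaussian concentration gives $(x_0)_j\prec1+\Sigma_{jj}^{1/2}$. Thus the vector $z:=u^{-1/2}x_y$, which is a function of $g_y$, satisfies
\begin{equation}\label{z}
\|z\|_\infty=O_*(\theta),\qquad |z|^2=1+O_*(u^{-1/2}).
\end{equation}
Finally, $\ip a{x_y}=\ip b{x_y}-yh(y)+\ip{r_y}{x_y}$. Combining this with \eqref{ax}, \eqref{hy} and \eqref{rx}, we get
\begin{equation}\label{TS}
T=T_y+O_*(u^{-1/2}),\qquad T_y:=\ip bz .
\end{equation}

Let $\eta:=\theta^{1/4}$, and note that $u^{-1/2}\le\theta\le2$. Choose a smooth function $\chi$ with $|\chi(s)-s_+|\le\eta$ and $|\chi^{(k)}|\le C\eta^{1-k}$ for $1\le k\le4$. Put $f_t(s):=\chi(\sgn(t)(s-t))$. By \eqref{Rint} we have $\int|e(y)|\,\dd t=O_*(\sqrt u)$. Hence \eqref{Deltaexp}, \eqref{Ekernel} and \eqref{TS} give
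\begin{equation}\label{EL}
\E L=1-\frac2u\int_{-n^\epsilon}^{n^\epsilon}\E\big[f_t(T_y)e(y)\big]\,\dd t+O_*(u^{-1/2}\eta).
\end{equation}

We evaluate the integrand conditionally on $g_y$. Write $\E_y$ for this conditional expectation, abbreviate $f=f_t$ and $P=P_y$, and let $Z$ be a standard normal variable. By \eqref{z} and \eqref{condvar}, Lindeberg's argument for the sum $T_y$ gives
\begin{equation}\label{CLT}
\E_yf(T_y)=\E f(Z)+O_*(\theta\eta^{-2}),\qquad \E_yf'(T_y)=\E f'(Z)+O_*(\theta\eta^{-3}).
\end{equation}
To treat $\Xi$, we expand $f(T_y)$ in one or two coordinates of $b$. For $j\ne k$,
\begin{align*}
\E_y\big[(b_j^2-s_j)f(T_y)\big]&=\kappa_jz_j\,\E_yf'(T_y)+O_*\big(z_j^2\eta^{-1}+|z_j|u^{-1/2}\big),\\
\E_y\big[b_jb_kf(T_y)\big]&=s_js_kz_jz_k\,\E_yf''(T_y)+O_*\big(|z_jz_k|\,\theta\eta^{-2}\big).
\end{align*}
We multiply these by $P_{jj}$ and $P_{jk}$, respectively, and sum. Since $0\le P\le I$, we have $\sum_{j\ne k}P_{jk}s_js_kz_jz_k=O_*(1)$. The sums $\sum_jP_{jj}|z_j|$ and $\sum_{j,k}|P_{jk}z_jz_k|$ are both $O_*(\sqrt u)$, by the Cauchy--Schwarz inequality and $\|P\|_{\mathrm{HS}}^2\le\Tr P$. With \eqref{CLT} we conclude that
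\begin{equation}\label{Xi}
\E_y\big[f(T_y)\,\Xi\big]=\E f'(Z)\sum_j\kappa_jP_{jj}z_j+O_*\big(\sqrt u\,\theta\eta^{-3}\big).
\end{equation}
The term $B$ is a function of $g_y$. Therefore \eqref{e}, \eqref{meantrace}, \eqref{CLT} and \eqref{Xi}, together with $\theta\eta^{-3}=\eta$, yield
\begin{equation}\label{integrand}
\E\big[f_t(T_y)e(y)\big]=\E\Psi(t,g_y)+O_*\big(\sqrt u\,\eta+\E R(y)\big),
\end{equation}
where for $v\in\R^n$
\[
\Psi(t,v):=\frac1{\sqrt u}\sum_j\kappa_jP(v)_{jj}\Big[(\Pi_Kv)_j\,\E f_t'(Z)-t\,v_j\,\E f_t(Z)\Big].
\]

If all $\kappa_j$ vanish, then $\Psi=0$, and $\int\E R(y)\,\dd t=O_*(1)$ by \eqref{Rint} with $q=3$. In this case \eqref{row2} follows from \eqref{EL} and \eqref{integrand}.

In the general case, \eqref{Rsimple} gives $\E R(y)=O_*(\sqrt u\,\omega)$, and it remains to show that the terms with $\Psi$ nearly cancel. As a function of $t$, the quantity $\E f_t(Z)$ is even and $\E f_t'(Z)$ is odd. Hence $\Psi(-t,v)=-\Psi(t,v)$. Moreover, $\Psi(t,g_{\pm y})=O_*(\sqrt u)$. So we only need to compare the laws of $g_y$ and $g_{-y}$. The density of $(g_y)_j$ with respect to the standard normal law is
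\[
\Lambda_j(y,v)=\E\,e^{-yva_j-y^2a_j^2/2}=\sum_{k\ge0}\frac{(-y)^k\,\E a_j^k}{k!}\,\mathrm{He}_k(v),
\]
where $\mathrm{He}_k$ are the Hermite polynomials. By Jensen's inequality $\Lambda_j\ge e^{-y^2/2}$. Since $\E a_j=0$ and $|ya_j|\le1$, orthogonality gives
\[
\E\big(\Lambda_j(y,Z)-\Lambda_j(-y,Z)\big)^2=4\sum_{k\ge3\text{ odd}}\frac{y^{2k}(\E a_j^k)^2}{k!}\le Cy^6 .
\]
The squared Hellinger distance between the laws of $(g_y)_j$ and $(g_{-y})_j$ is therefore at most $Cy^6$. By tensorization, the total variation distance between the laws of $g_y$ and $g_{-y}$ is at most $C\sqrt n\,|y|^3$. As $\sqrt n\,u^{-3/2}\le\omega+u^{-1/2}$, we obtain
\[
\E\Psi(t,g_y)+\E\Psi(-t,g_{-y})=O_*\big(\sqrt u\,\omega+1\big).
\]
Inserting this and \eqref{integrand} into \eqref{EL} proves \eqref{row2}.\qed

\section{Appendix: Proof of Corollary \ref{cor:l1}}

The cone $\cD$ contains a subspace of dimension $k-1$. Hence $\delta:=\delta(\cD)\ge k-1$, and the assumptions of Theorem \ref{thm:main} on the size of $\delta$ hold, with $\alpha/2$ in place of $\alpha$. The polar cone consists of the vectors $z$ such that, for some $t\ge0$, $z_j=ts_j$ on $S$ and $|z_j|\le t$ outside $S$. By \eqref{proj},
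\begin{equation}\label{l1formula}
|\Pi_{\cD}g|^2=\min_{t\ge0}\Big[\sum_{j\in S}(g_j-ts_j)^2+\sum_{j\notin S}(|g_j|-t)_+^2\Big].
\end{equation}
The minimizer $t_*$ is at most $\|g\|_\infty$, and $(\Pi_{\cD}g)_j=g_j-t_*s_j$ for $j\in S$. The cone $\cD\cap e_j^\perp$ obeys the same formula with the $j$-th summand deleted. Inserting its minimizer into \eqref{l1formula}, we find
\[
\delta(\cD)-\delta(\cD\cap e_j^\perp)\le4\,\E\|g\|_\infty^2\le C\log n .
\]
So \eqref{influence} holds with $\gamma=1/2$, and Theorem \ref{thm:main} applies with $W=\delta^{49/100}$.

We next show that $\sigma^2\ge c\delta$. Let $\mu:=\E\Pi_{\cD}g$. As $\cD$ is polyhedral, $V=\operatorname{div}\Pi_{\cD}(g)$. Integrating by parts twice and using \eqref{proj}, we get
\[
\E\big[V\ip g\mu\big]=\E\big[|\Pi_{\cD}g|^2\ip g\mu\big]-|\mu|^2=|\mu|^2 .
\]
The Cauchy--Schwarz inequality then gives $\sigma^2\ge|\mu|^2\ge k(\E t_*)^2$.

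Differentiating the expression in \eqref{l1formula}, we see that $t_*\ge t_0$ whenever
\begin{equation}\label{tstar}
\sum_{j\notin S}(|g_j|-t_0)_+>kt_0-\sum_{j\in S}s_jg_j .
\end{equation}
Take $t_0=c_0\sqrt{\log(n/k)}$. We have $\E(|g_1|-t_0)_+\ge ce^{-t_0^2}$ and $k\le(1-\alpha)n$. So for a small $c_0=c_0(\alpha)>0$, the left side of \eqref{tstar} has mean at least $2kt_0$. Its variance is at most a constant times its mean. By Chebyshev's inequality, \eqref{tstar} holds with probability tending to one, and therefore $\sigma^2\ge ck\log(n/k)$. On the other hand, $\delta\le Ck\log(en/k)$ by \cite[Proposition 3.10]{CRPW12}. Since $\log(n/k)\ge\alpha$, this proves $\sigma^2\ge c\delta$.

Thus \eqref{GNP} applies and $W=o(\sigma)$. The limit in Corollary \ref{cor:l1} follows from \eqref{left}, \eqref{crofton} and the uniform continuity of $\Phi$.\qed

\end{document}
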